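\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\CW}{\mathcal W}
\newcommand{\CA}{\mathcal A}
\newcommand{\CS}{\mathcal S}
\newcommand{\CC}{\mathcal C}
\newcommand{\CM}{\mathcal M}
\newcommand{\CH}{\mathcal H}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Acirc}{\mathring A}
\newcommand{\dmu}{\,\mathrm d\mu}

\title{Surfaces of Willmore type with prescribed area in closed three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
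\maketitle

\begin{abstract}
We show that every closed Riemannian three-manifold contains a smooth, connected, embedded surface of Willmore type with positive mean curvature and area $a$, for every $a$ below the least area of a closed minimal surface. No assumption on the curvature is needed. If the Ricci curvature is positive, we obtain minimizers of the Willmore functional among all immersed surfaces of area $a$, and every minimizer is embedded, connected and mean convex. Such results were known for small area.

Under a lower bound on the scalar curvature, the Hawking mass of the surfaces is non-negative and monotone in $a$. We also derive a sharp upper bound for the least area of a minimal surface in terms of the systole.
\end{abstract}

\section{Introduction}

Surfaces of Willmore type were introduced by Lamm, Metzger and Schulze \cite{LMS11} as surfaces adapted to the Hawking mass, and Lamm and Metzger \cite{LM10} analyzed them in small geodesic balls. In both settings they are close to round spheres. In this paper we construct them in arbitrary closed three-manifolds, in a range of areas where no model surface is available.

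A surface $\Sigma$ is of Willmore type if it is a critical point of
\[
\CW(\Sigma)=\frac12\int_\Sigma H^2\dmu
\]
under variations that fix its area $|\Sigma|$. Equivalently, there is $\lambda\in\mathbf R$ with
\begin{equation}\label{eq:willmore}
\Delta H+H|\Acirc|^2+H\Ric(\nu,\nu)+\lambda H=0.
\end{equation}
Here $H$ is the sum of the principal curvatures, $\Acirc$ the trace free second fundamental form and $\nu$ the unit normal. For a closed connected Riemannian three-manifold $(M,g)$ we set
\[
a_0=\inf\{|\Gamma| : \Gamma\subset M\text{ is a smooth closed embedded minimal surface}\}.
\]
This number is positive by the monotonicity formula and finite by min-max theory \cite{Pitts}. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a closed connected Riemannian three-manifold. For every $a\in(0,a_0)$ there is a smooth, closed, connected, embedded surface $\Sigma_a=\del\Omega_a$ such that
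\begin{enumerate}
\item $\Sigma_a$ is of Willmore type and $|\Sigma_a|=a$,
\item $H>0$ on $\Sigma_a$, and
\item $\Sigma_a$ minimizes $\CW$ among the surfaces of area $a$ in a $C^2$-neighborhood of $\Sigma_a$.
\end{enumerate}
Given a finite connected graph $G\subset M$, one can require in addition that $\Omega_a$ contains an isotopic copy of $G$. If $M$ is orientable, then $\Omega_a$ is a handlebody.
\end{theorem}

For instance, if $M$ is orientable and $G$ carries $\pi_1(M)$, the genus of $\Sigma_a$ is at least the rank of $\pi_1(M)$. Unless a graph is specified, $\Sigma_a$ denotes a surface given by our construction when $G$ is a point. In positive curvature these surfaces solve the unrestricted minimization problem.

\begin{theorem}\label{thm:global}
Assume that $\Ric\ge0$ and $a\in(0,a_0)$. Then $\CW(\Sigma)\ge\CW(\Sigma_a)$ for every smooth closed immersed surface $\Sigma$ of area $a$, whatever its topology and number of components. If $\Ric>0$ and equality holds, then $\Sigma$ is embedded, connected, and bounds a domain with $H>0$.
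\end{theorem}

The threshold in theorem~\ref{thm:global} is optimal: if $a$ is the area of a closed minimal surface, all minimizers have $H\equiv0$. The a priori estimates behind theorem~\ref{thm:main} are derived in section~\ref{sec:apriori}, and the theorem is proved in section~\ref{sec:proof}.

For constant mean curvature surfaces, existence in every closed three-manifold follows from the isoperimetric problem or from min-max theory \cite{ZZ}. For surfaces of Willmore type, two kinds of results were available. The first kind concerns perturbative regimes. Lamm and Metzger \cite{LM13} found smooth minimizers of sufficiently small area, see also Chen and Li \cite{ChenLi}. Small spheres were studied further in \cite{LaM,IMM20,LMS20}, small tori in \cite{IMM17}, and large spheres in asymptotically Schwarzschild ends in \cite{LMS11,EK}. The second kind is due to Mondino and Rivi\`ere \cite{MR}. They minimize among spheres of arbitrary prescribed area and obtain a bubble tree of immersed spheres that may have branch points. For other minimization problems under curvature assumptions see \cite{KMS,Men}. To our knowledge, theorem~\ref{thm:main} is the first existence result for smooth embedded non-minimal solutions of \eqref{eq:willmore} in a general closed manifold that does not require small area. We do not determine the genus of $\Sigma_a$, and we do not claim that these surfaces form a foliation.

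The proof rests on the observation of Huisken and Ilmanen \cite{HI} that $\CW$ does not increase when a domain is replaced by its outward minimizing hull. Two things prevent a direct use of this fact. First, in a closed manifold the hull of every set is $M$. We therefore form hulls only among the sets that can be shrunk to the empty set through boundaries of area less than $a_0$. By the min-max theorem, $M$ is not one of them. Second, passing to the hull changes the area. We therefore prescribe the area of the hull instead of the area of the surface. At a domain which is its own unique hull, these two quantities agree to first order. Hence a minimizer satisfies the Euler--Lagrange equation with no contribution from an obstacle, and the maximum principle gives $H>0$. Positivity of $H$ turns the equation into a stability inequality, as observed in \cite{LM13}, and this yields a curvature estimate. The lower bound for $\lambda$, which is a hypothesis in \cite{LM10}, comes from the fact that no stationary varifold fits inside the sets that we consider.

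Section~\ref{sec:profile} treats the minimal energy as a function of $a$. It contains the proof of theorem~\ref{thm:global} and of two further results. For $k\in\mathbf R$ define the Hawking mass
\[
m_k(\Sigma)=\frac{|\Sigma|^{1/2}}{(16\pi)^{3/2}}\big(16\pi-2\CW(\Sigma)-4k|\Sigma|\big).
\]
In \cite{LM10} the quantity $m_0$ is computed to leading order on small surfaces. The next theorem is a global counterpart.

\begin{theorem}\label{thm:hawking}
If $\Sc\ge6k$, then $a\mapsto m_k(\Sigma_a)$ is continuous, non-negative and non-decreasing on $(0,a_0)$. It is positive everywhere unless $g$ has constant sectional curvature $k$.
\end{theorem}

For $k>0$ this gives another proof of the known bound $a_0\le4\pi/k$, cf.\ \cite{MN12,Song}. Taking for $G$ a non-contractible loop leads to an inequality that we have not found in the literature. Let $\sys(M)$ be the length of the shortest such loop.

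\begin{theorem}\label{thm:systole}
Assume that $M$ is orientable and not simply connected, and that $\Sc-\Ric(e,e)\ge4$ for all unit vectors $e$, as is the case if $\Ric\ge2g$. Then
\[
a_0\le\pi\sys(M).
\]
Equality holds for all round lens spaces $S^3/\mathbf Z_n$ with $n\ge3$.
\end{theorem}

\section{Preliminaries}\label{sec:prelim}

Here we fix the notation and set up the hulls on which the variational problem is based.

\subsection{Notation}

Throughout, $(M,g)$ is smooth, closed and connected. Constants $C$ may depend on $(M,g)$ and may change from one occurrence to the next. We write $P(E)$ for the perimeter of $E\subset M$, and we identify sets of finite perimeter that differ by a null set. The open $t$-neighborhood of a set $Z$ is denoted by $N_t(Z)$.

A \emph{domain} is an open set $\Omega$, not necessarily connected, with non-empty boundary $\Sigma=\del\Omega$, such that near every boundary point there are smooth coordinates in which $\Omega=\{x_3<u(x_1,x_2)\}$ with $u\in W^{2,4}$. In particular $\Sigma$ is of class $C^{1,1/2}$. The normal $\nu$ points outward, and the second fundamental form $A$ is positive on small balls.

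In such coordinates the area is $\int J(x,u,Du)\,dx$, where $J(x,z,\xi)$ is smooth and $J_{\xi\xi}>0$. Its Euler--Lagrange operator is
\[
\CM u=-\del_i\big(J_{\xi_i}(x,u,Du)\big)+J_z(x,u,Du)=H\sqrt{\det g}.
\]
We use two standard facts from elliptic theory \cite[Chapters 8 and 9]{GT}. If $u\in C^{1,\alpha}$ and $\CM u\in L^p$ with $2\le p<\infty$, then $u\in W^{2,p}_{\rm loc}$. Moreover, bounds for $\|u\|_{C^1}$ and $\|\CM u\|_{L^4}$ imply interior bounds in $W^{2,4}$.

\subsection{The Willmore functional}

For $\eps\in[0,1]$ let
\[
f_\eps(H)=\tfrac12H^2+\tfrac\eps4H^4,\qquad
\CW_\eps(\Sigma)=\int_\Sigma f_\eps(H)\dmu,\qquad w=f_\eps'(H)=H+\eps H^3.
\]
We write $\delta_X$ for the derivative along the flow of a smooth vector field $X$ on $M$. Moving $\Sigma$ by a diffeomorphism is the same as pulling back the metric. The mean curvature in the new metric is an affine function of $A$, with coefficients depending smoothly on the position, the normal and the $1$-jet of the metric. Hence, for the boundary of any domain, $\CW_\eps$ is smooth along smooth families of diffeomorphisms, and
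\begin{equation}\label{eq:varbound}
|\delta_X\CW_\eps(\Sigma)|\le C_X\int_\Sigma |w|(1+|A|)+f_\eps(H)\dmu.
\end{equation}
The equation that we shall solve is
\begin{equation}\label{eq:weak}
\delta_X\CW_\eps(\Sigma)=\lambda\,\delta_X|\Sigma|\qquad\text{for all }X.
\end{equation}
A normal variation with speed $\varphi$ changes $H$ by $-\Delta\varphi-(|A|^2+\Ric(\nu,\nu))\varphi$. For smooth $\Sigma$, equation \eqref{eq:weak} is therefore equivalent to
\begin{equation}\label{eq:strong}
\Delta w+qw=0,\qquad q=|A|^2+\Ric(\nu,\nu)+\frac{\lambda-f_\eps(H)}{1+\eps H^2}.
\end{equation}
For $\eps=0$ this is \eqref{eq:willmore}. Since $0\le f_\eps(H)\le\frac12H^2(1+\eps H^2)$, we have
\begin{equation}\label{eq:q}
|\Acirc|^2-C-|\lambda|\le q\le|A|^2+C+|\lambda|.
\end{equation}
If $\eps=0$ and $H>0$, we can divide by $H$ and integrate, as in \cite{LMS11,LM10}. This gives
\begin{equation}\label{eq:lambda}
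\lambda|\Sigma|=-\int_\Sigma|\nabla\log H|^2+|\Acirc|^2+\Ric(\nu,\nu)\dmu.
\end{equation}
Finally, the Gauss equation and the Gauss--Bonnet theorem imply
\begin{equation}\label{eq:gauss}
\CW(\Sigma)=4\pi\chi(\Sigma)+\int_\Sigma|\Acirc|^2+2\Ric(\nu,\nu)-\Sc\dmu.
\end{equation}

\subsection{Sets that can be shrunk}

A path $(E_t)_{t\in[0,1]}$ of sets is \emph{admissible} if it is continuous in $L^1$ and $\sup_tP(E_t)<a_0$. Let $\CS$ be the family of sets that are joined to $\emptyset$ by an admissible path. Interpolation results like the following are common in min-max theory, cf.\ \cite{CL}.

\begin{lemma}\label{lem:join}
For each $b<a_0$ there is $v=v(b)>0$ such that any two sets $E,F$ with $P(E),P(F)\le b$ and $\Vol(E\triangle F)\le v$ are joined by an admissible path.
\end{lemma}

\begin{proof}
Let $K$ minimize the perimeter among the sets with $E\cap F\subset K\subset E\cup F$. By symmetry it suffices to join $E$ to $K$. Let $D$ be the set of points at which $E\triangle K$ has density one.

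Cover $M$ by small balls $B_r(x_1),\dots,B_r(x_N)$. By the coarea formula there are $r_i\in(r,2r)$ with $\CH^2(D\cap\del B_{r_i}(x_i))\le v/r$. We can arrange that these spheres meet the reduced boundaries of $E$ and $K$ in $\CH^2$-null sets. Inflating the balls one after the other, from radius $0$ to radius $r_i$, we get an increasing family $U_t$ from $\emptyset$ to $M$. Put
\[
E_t=(K\cap U_t)\cup(E\setminus U_t),\qquad K_t=(E\cap U_t)\cup(K\setminus U_t).
\]
For all but countably many $t$ we have, by \cite[Theorem 16.16]{Maggi},
\[
P(E_t)+P(K_t)\le P(E)+P(K)+2\CH^2(D\cap\del U_t).
\]
Since $P(K)\le P(K_t)$, this gives $P(E_t)\le b+2Nv/r+Cr^2$. By lower semicontinuity the bound holds for all $t$. Now choose first $r$ and then $v$.
\end{proof}

\begin{lemma}\label{lem:S}
Let $b<a_0$.
\begin{enumerate}
\item $M\notin\CS$, and $\CS\cap\{P\le b\}$ is compact in $L^1$.
\item If $P(D)<a_0$, then $D\in\CS$ or $M\setminus D\in\CS$.
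\item If $F_j\in\CS$ with $P(F_j)\le b$ and $\phi_j$ are diffeomorphisms with $\phi_j\to\id$ in $C^1$, then $\phi_j(F_j)\in\CS$ for large $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Almgren--Pitts theorem, the infimum of $\sup_tP(E_t)$ over all $L^1$-continuous paths from $\emptyset$ to $M$ is the area, counted with multiplicity, of a smooth closed embedded minimal surface. See \cite{Pitts}, and \cite[Section 1]{CLS} for this formulation. Thus $M\notin\CS$. Compactness follows from $BV$-compactness and lemma~\ref{lem:join}. The same two facts give the third claim, because they show that $\Vol(\phi_j(F_j)\triangle F_j)\to0$ and then allow us to join these sets.

For the second claim, minimize $P$ among the sets that are joined to $D$ by an admissible path. By lemma~\ref{lem:join} a minimizer exists and minimizes perimeter in small balls. Its boundary is a smooth embedded minimal surface of area less than $a_0$, hence empty. So $D$ is joined to $\emptyset$ or to $M$.
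\end{proof}

\subsection{Hulls}

For a non-empty open set $U$ define
\[
\CA(U)=\inf\{P(E):U\subset E\in\CS\},
\]
with $\CA(U)=a_0$ if there is no such $E$. If $\CA(U)<a_0$, lemma~\ref{lem:S} shows that the infimum is attained and positive. We call any minimizer a \emph{hull} of $U$. The function $\CA$ is monotone under inclusion. Applying lemma~\ref{lem:S} to hulls, with $\phi_j$ and with $\phi_j^{-1}$, we get
\begin{equation}\label{eq:Acont}
\CA(\phi_j(U))\to\CA(U)\qquad\text{if }\phi_j\to\id\text{ in }C^1.
\end{equation}
If $E$ is a hull of $U$ and $P(E)\le b<a_0$, then
\begin{equation}\label{eq:local}
P(E)\le P(F)\qquad\text{whenever }U\subset F\text{ and }\Vol(E\triangle F)\le v(b).
\end{equation}
Indeed, a set $F$ violating this would belong to $\CS$ by lemma~\ref{lem:join}.

We call a domain \emph{outward minimizing} if it is a hull of itself, and \emph{strictly outward minimizing} if it is its only hull. By \eqref{eq:local} an outward minimizing domain has $H\ge0$. The hulls in the next lemma are outward minimizing. By compactness there is one of largest volume among them. We call it a \emph{maximal hull}; it is strictly outward minimizing.

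\begin{lemma}\label{lem:hull}
Let $U$ be a domain, or let $U=N_\delta(Z)$ with $Z\ne\emptyset$ and $\delta$ less than the injectivity radius. Assume $\CA(U)<a_0$ and let $E$ be a hull of $U$. Then $E$ is a domain, $H=0$ on $\del E\setminus\del U$, and $E$ is connected if $U$ is. If $U$ is a domain, then $0\le H_{\del E}\le H_{\del U}$ almost everywhere on $\del E\cap\del U$. In particular, in this case,
\[
\CW_\eps(\del E)\le\CW_\eps(\del U).
\]
\end{lemma}

\begin{proof}
Away from $\overline U$ the set $E$ locally minimizes perimeter, so its boundary is smooth and minimal there.

Let $U$ be a domain. By \eqref{eq:local} and the regularity theorem for the obstacle problem \cite[Theorem 1.3]{HI}, $\del E$ is of class $C^{1,1/2}$. Near a contact point, $\del E$ and $\del U$ are graphs of functions $u\ge\psi$. The distribution $\CM u$ is a non-negative measure supported in $\{u=\psi\}$. We bound it by the argument of Lewy and Stampacchia. For a test function $\eta\ge0$ and $\theta=(1-(u-\psi)/\tau)_+$ we have $\langle\CM u,\eta\rangle=\langle\CM u,\eta\theta\rangle$. Writing $[\,\cdot\,]$ for the value at $u$ minus the value at $\psi$,
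\[
\langle\CM u-\CM\psi,\eta\theta\rangle
=\int\theta\big([J_\xi]\cdot D\eta+[J_z]\eta\big)
-\frac1\tau\int_{\{0<u-\psi<\tau\}}\eta\,[J_\xi]\cdot D(u-\psi).
\]
The first integral tends to zero as $\tau\to0$, since $Du=D\psi$ on the contact set. By convexity $[J_\xi]\cdot D(u-\psi)\ge-C|u-\psi|$. So the second term is at most a constant times the measure of $\{0<u-\psi<\tau\}$, which also tends to zero. We conclude that
\[
0\le\CM u\le\mathbf 1_{\{u=\psi\}}\,\CM\psi\in L^4.
\]
This gives $u\in W^{2,4}$ and the inequality for $H$.

Now let $U=N_\delta(Z)$. Let $B$ be a ball of radius $\delta$, and $r$ the distance from its center. The divergence theorem for the field $\delta^{-1}r\del_r$ gives $P(B)-P(F\cap B)\le\Lambda\Vol(B\setminus F)$ for every $F$, where $\Lambda=\Lambda(\delta)$. Hence
\[
P(F\cup B)\le P(F)+\Lambda\Vol(B\setminus F).
\]
As $U$ is a countable union of such balls, the same inequality holds with $U$ in place of $B$. If $E\triangle F$ lies in a small ball, \eqref{eq:local} yields
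\[
P(E)\le P(F\cup U)\le P(F)+\Lambda\Vol(E\setminus F).
\]
By the regularity theory for almost minimizers \cite[Part III]{Maggi}, $\del E$ is of class $C^{1,\alpha}$, and $|H|\le\Lambda$ weakly. So $E$ is a domain.

In both cases every component of $\del E$ meets $\del U$, since otherwise it would be a minimal surface of area less than $a_0$. Thus every component of $E$ meets $U$.
\end{proof}

We shall also use the following consequence of the divergence theorem. Let $\Omega$ be a $C^2$ domain and $d$ the distance from $\Omega$. If $d$ is $C^2$ with $\Delta d\ge0$ on $\{0<d<\tau\}$, then
\begin{equation}\label{eq:calib}
P(\Omega)\le P(E)\qquad\text{whenever }\Omega\subset E\Subset N_\tau(\Omega).
\end{equation}

\section{A priori estimates}\label{sec:apriori}

The aim of this section is to bound the curvature and the Lagrange parameter of outward minimizing solutions of \eqref{eq:strong}, uniformly in $\eps$.

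\subsection{Compactness of outward minimizing domains}

Our use of one-sided minimization in the next proof is inspired by White \cite{White00}.

\begin{proposition}\label{prop:compact}
Let $E_j$ be outward minimizing domains with $P(E_j)\le b<a_0$ and $\int_{\del E_j}H^4\dmu\le C$. After passing to a subsequence, there are an outward minimizing domain $E$ and $C^1$-diffeomorphisms $\psi_j\to\id$ in $C^1$ with $E_j=\psi_j(E)$. As local graphs, the boundaries converge weakly in $W^{2,4}$. In particular,
\[
P(E_j)\to P(E),\qquad \CW_\eps(\del E)\le\liminf\CW_\eps(\del E_j).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a uniform graph radius.} Put $\Sigma_j=\del E_j$ and fix $\rho_0$ less than half the injectivity radius. For $x\in\Sigma_j$ let $\rho_j(x)$ be the supremum of all $\rho\le\rho_0$ such that, in normal coordinates at $x$, a neighborhood of $x$ in $\Sigma_j$ is a graph of slope at most one over the disc of radius $\rho$ in $T_x\Sigma_j$. Then $\rho_j=\inf_x\rho_j(x)>0$.

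Suppose that $\rho_j\to0$ along a subsequence. Choose $x_j$ with $\rho_j(x_j)\le2\rho_j$ and rescale by $\rho_j^{-1}$. The rescaled surfaces have graph radius at least one, and $H\to0$ in $L^4$. By the interior $W^{2,4}$ estimate they subconverge locally in $C^1$, as immersions based at $x_j$, to a complete connected two-sided minimal surface $\iota:\Sigma_\infty\to\mathbf R^3$. It is not a plane, because the rescaled graph radius at $x_j$ is at most two.

We claim that $\Sigma_\infty$ is stable. Let $\varphi\ge0$ be smooth with compact support and set $\Psi(x,s)=\iota(x)+s\nu(x)$. This is a local diffeomorphism for $x$ near the support of $\varphi$ and small $|s|$. A part of the rescaled $\Sigma_j$ is parametrized injectively by $\Psi(x,u_j(x))$, where $u_j\to0$ in $C^1$. For small $t>0$ add to $E_j$ the region
\[
\{\Psi(x,s):u_j(x)<s<u_j(x)+t\varphi(x)\}.
\]
The graph of $u_j$ over $\{\varphi>0\}$ disappears from the essential boundary. Any new boundary lies in the graph of $u_j+t\varphi$ over the same set. This is true even if the region meets other sheets. By \eqref{eq:local}, the second graph has at least the area of the first. Letting $j\to\infty$ and then $t\to0$, we see that the second variation of area is non-negative on $\varphi$. By approximation it is non-negative on $|\varphi|$, and hence on $\varphi$, for every test function $\varphi$. So $\Sigma_\infty$ is stable and therefore a plane \cite{FCS}, a contradiction.

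\emph{Step 2: the limit is embedded.} We now have a uniform graph radius, uniform $W^{2,4}$ bounds and bounded area. As in \cite{Langer}, suitable parametrizations of a subsequence converge in $C^1$ to an immersion of a closed surface, and the local graphs converge weakly in $W^{2,4}$. The limit has $H\ge0$.

Suppose that $m\ge2$ sheets of the limit pass through a point $y$. They are tangent at $y$, since the $\Sigma_j$ are embedded. In a small coordinate cylinder around $y$, the surface $\Sigma_j$ thus consists of graphs $u_j^1<\dots<u_j^m$. Their limits $u^1\le\dots\le u^m$ agree to first order at the origin. The layers between the graphs belong alternately to $E_j$ and to its complement.

If one of these layers belongs to the complement for infinitely many $j$, fill it in over the disc of radius $s$. This removes area at least $cs^2$, with $c>0$. As $j\to\infty$, it adds area at most $Cs\sup_{|x|\le s}(u^m-u^1)=o(s^2)$. For small $s$ this contradicts \eqref{eq:local}.

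Hence $m=2$, and the layer belongs to $E_j$. Then $\CM u^2\ge0\ge\CM u^1$. So $u^2-u^1\ge0$ is a weak supersolution of a linear uniformly elliptic equation with bounded coefficients, and it vanishes at the origin. By the weak Harnack inequality \cite[Theorem 8.18]{GT}, $u^1=u^2$ near the origin, and thus $\CM u^1=0$ there. The set of multiple points is compact, and we have shown that it is locally a smooth minimal graph. If it were non-empty, it would be a closed embedded minimal surface of area less than $a_0$.

So the limit is embedded. For large $j$, both it and $\Sigma_j$ are graphs over one nearby smooth surface, which gives $E$ and $\psi_j$. By lemma~\ref{lem:S} and \eqref{eq:Acont}, $E\in\CS$ and $\CA(E)=\lim\CA(E_j)=P(E)$. Lower semicontinuity follows from the convexity of $f_\eps$.
\end{proof}

\subsection{Stationary varifolds}

The following lemma uses that distance neighborhoods of a stationary varifold are almost barriers, cf.\ \cite{White16}.

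\begin{lemma}\label{lem:varifold}
An open set $U$ with $\CA(U)<a_0$ does not contain the support of a non-zero stationary $2$-varifold in $M$.
\end{lemma}

\begin{proof}
Suppose that such a support $Z$ lies in $U$. For small $\delta$ we have $N_\delta(Z)\subset U$. Let $E_\delta$ be a hull of $N_\delta(Z)$, so that $P(E_\delta)\le\CA(U)$. We claim that $0\le H\le C\delta$ almost everywhere on $\del E_\delta$.

By lemma~\ref{lem:hull} it suffices to consider points $x\in\del E_\delta$ with $d(x,Z)=\delta$. We may assume that $\del E_\delta$ has a second order Taylor expansion at $x$ given by its weak derivatives, since this holds almost everywhere for $W^{2,4}$ graphs. Let $y\in Z$ be a nearest point. The ball $B_\delta(y)$ lies in $E_\delta$ and touches its boundary at $x$.

For $\eta>0$ choose a small smooth disc $S$ through $x$, disjoint from $E_\delta$, whose second fundamental form at $x$ is $A-\eta g$. This form is strictly smaller than that of $\del B_\delta(y)$. Hence $S$ has no focal point on the segment from $x$ to $y$, and its inward parallel surface $S'$ at distance $\delta$ is smooth near $y$. Since $d(Z,S)\ge\delta$, the set $Z$ lies locally on the inner side of $S'$ and touches it at $y$. The maximum principle for stationary varifolds \cite{White10} gives $H_{S'}(y)\le0$. In the outward direction, the mean curvature of the parallel surfaces has derivative $-|A|^2-\Ric(\nu,\nu)\le C$. Thus $H(x)-2\eta=H_S(x)\le C\delta$, and the claim follows.

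By proposition~\ref{prop:compact}, a sequence of the $E_\delta$ converges to a domain with $H=0$ and perimeter less than $a_0$. This contradicts the definition of $a_0$.
\end{proof}

\subsection{The curvature estimate}

In the rest of this section, $I\subset(0,a_0)$ is a compact interval. We consider smooth outward minimizing domains $\Omega$ whose boundary $\Sigma$ satisfies
\begin{equation}\label{eq:hyp}
\Sigma\text{ is connected},\quad|\Sigma|\in I,\quad H>0,\quad
\text{\eqref{eq:strong} holds for some }\eps\in[0,1],\ \lambda\in\mathbf R.
\end{equation}

\begin{lemma}\label{lem:curv}
There is $C=C(I)$ such that \eqref{eq:hyp} implies $\max_\Sigma|A|\le C(1+|\lambda|)^{1/2}$.
\end{lemma}

\begin{proof}
Otherwise there are $\Sigma_j$ for which $\kappa_j=\max|A|$ satisfies $\kappa_j^2/(1+|\lambda_j|)\to\infty$. Rescale by $\kappa_j$ around a point where the maximum is attained. Then $|A|\le1$, and by \eqref{eq:q} the rescaled potential satisfies $|\Acirc|^2-o(1)\le q\le1+o(1)$.

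The function $w$ is a positive solution of $\Delta w+qw=0$. The Harnack inequality and the H\"older estimate therefore bound the local $C^{0,\alpha}$ seminorm of $\log w$. Since $d\log w/d\log H\ge1$ for every $\eps$, the same bound holds for $\log H$. The rescaled mean curvature is bounded, so it is locally bounded in $C^{0,\alpha}$. By the Schauder estimates, a subsequence converges locally in $C^2$ to a complete connected immersed surface $\Sigma_\infty$ in $\mathbf R^3$, with $|A|=1$ at the base point.

Because \eqref{eq:strong} has a positive solution, $\int q\varphi^2\dmu\le\int|\nabla\varphi|^2\dmu$ on $\Sigma_j$. In the limit,
\[
\int_{\Sigma_\infty}|\Acirc|^2\varphi^2\dmu\le\int_{\Sigma_\infty}|\nabla\varphi|^2\dmu
\]
for all Lipschitz $\varphi$ with compact support. Comparing $\Omega_j$ with $\Omega_j\cup B_r(x)$ in \eqref{eq:local} gives $|\Sigma_j\cap B_r(x)|\le Cr^2$ for all $r$ below a fixed radius. So $\Sigma_\infty$ has quadratic area growth, and logarithmic cut-off functions show that $\Acirc\equiv0$. Thus $\Sigma_\infty$ is a round sphere. As $\Sigma_j$ is connected, $|\Sigma_j|=O(\kappa_j^{-2})$, which contradicts $|\Sigma_j|\in I$.
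\end{proof}

\subsection{The estimate for $\lambda$}

\begin{theorem}\label{thm:estimate}
For every $C_0$ there is $C=C(I,C_0)$ such that \eqref{eq:hyp} and $\CW_\eps(\Sigma)\le C_0$ imply
\[
|\lambda|+\max_\Sigma|A|\le C.
\]
\end{theorem}

\begin{proof}
By lemma~\ref{lem:curv} it suffices to bound $\lambda$. Suppose that $|\lambda_j|\to\infty$ for a sequence $\Sigma_j=\del\Omega_j$. Since $w\le C(1+f_\eps(H))$, we obtain from \eqref{eq:varbound}, \eqref{eq:weak} and lemma~\ref{lem:curv} that
\[
|\lambda_j|\,\big|\delta_X|\Sigma_j|\big|\le C_X(1+|\lambda_j|)^{1/2}
\]
for every $X$. Hence a subsequence of the $\Sigma_j$ converges to a non-zero stationary varifold. Let $Z$ be its support.

Choose $\kappa>0$ with $\Ric\ge-2\kappa^2g$. Up to the cut locus, the Jacobian of $x\mapsto\exp_x(t\nu)$ is at most $(\cosh\kappa t+\frac H{2\kappa}\sinh\kappa t)^2$, see \cite{HK}. For $0<t\le1$ this gives
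\[
P(N_t(\Omega_j))\le|\Sigma_j|+Ct\int_{\Sigma_j}1+H^2\dmu\le\max I+Ct.
\]
So there is $t_0>0$, independent of $j$, such that the sets $N_t(\Omega_j)$ with $t\le t_0$ form an admissible path starting at $\Omega_j$. Therefore $N_{t_0}(\Omega_j)\in\CS$. For large $j$ this set contains $Z$, contradicting lemma~\ref{lem:varifold}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix a finite connected graph $G\subset M$, possibly a point. For $a\in(0,a_0)$ let $\CC(a)$ be the class of connected domains $\Omega$ with $\CA(\Omega)=a$ that contain the image of $G$ under a $C^1$-diffeomorphism isotopic to the identity. We minimize $\CW_\eps(\del\Omega)$ in $\CC(a)$, first for $\eps>0$ and then for $\eps=0$.

\subsection{The regularized problem}

\begin{lemma}\label{lem:exist}
The class $\CC(a)$ is not empty. For $\eps\in(0,1]$ it contains a strictly outward minimizing domain that minimizes $\CW_\eps$ in $\CC(a)$.
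\end{lemma}

\begin{proof}
Let $\Omega_0$ be a smooth connected neighborhood of $G$ with perimeter less than $a$ and volume less than $v(a)$. By lemma~\ref{lem:join} it belongs to $\CS$, so $\CA(\Omega_0)<a$.

There is a smooth closed ball in $M$ whose complement has volume less than $v(a)$: take a slightly shrunken complement of a cut locus. By the disc theorem, there is a smooth isotopy $\phi_t$ with $\phi_0=\id$ such that $\phi_1(\Omega_0)$ contains this ball. Then $\CA(\phi_1(\Omega_0))>a$, for otherwise lemma~\ref{lem:join} would join a hull of this set to $M$. By \eqref{eq:Acont}, some $\phi_t(\Omega_0)$ belongs to $\CC(a)$.

By lemma~\ref{lem:hull}, passing to a hull preserves $\CC(a)$ and does not increase $\CW_\eps$. So there is a minimizing sequence of outward minimizing domains. Since $\eps>0$, proposition~\ref{prop:compact} applies and gives a minimizer in $\CC(a)$. Replace it by a maximal hull.
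\end{proof}

\subsection{The Euler--Lagrange equation}

The next lemma shows that the constraint $\CA=a$ acts like an area constraint. It is an instance of Danskin's principle for differentiating a minimum \cite{Danskin}.

\begin{lemma}\label{lem:danskin}
Let $\Omega$ be strictly outward minimizing and $\Sigma=\del\Omega$. Let $\phi_s$, $s\in\mathbf R^2$, be a smooth family of diffeomorphisms with $\phi_0=\id$ and $\del_{s_i}\phi_s|_{s=0}=X_i$. Then
\[
\CA(\phi_s(\Omega))=|\Sigma|+\sum_is_i\,\delta_{X_i}|\Sigma|+o(|s|).
\]
\end{lemma}

\begin{proof}
For small $s$ we have $\phi_s(\Omega)\in\CS$, which gives the upper bound. For the lower bound let $F_s$ be a hull of $\phi_s(\Omega)$ and put $E_s=\phi_s^{-1}(F_s)$. Then $\Omega\subset E_s\in\CS$ by lemma~\ref{lem:S}. Hence
\[
|\Sigma|\le P(E_s)\le(1+C|s|)P(F_s)\le|\Sigma|+C|s|.
\]
Every $L^1$ limit of the $E_s$ as $s\to0$ is thus a hull of $\Omega$, and so equals $\Omega$. The perimeters converge as well. By Reshetnyak's continuity theorem \cite[Section 20.3]{Maggi}, $\delta_{X_i}P(E_s)\to\delta_{X_i}|\Sigma|$. Therefore
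\[
P(F_s)=P(E_s)+\sum_is_i\,\delta_{X_i}P(E_s)+O(|s|^2)
\ge|\Sigma|+\sum_is_i\,\delta_{X_i}|\Sigma|+o(|s|).\qedhere
\]
\end{proof}

Now let $\eps\in[0,1]$, and let $\Omega$ be a strictly outward minimizing minimizer of $\CW_\eps$ in $\CC(a)$. Its boundary $\Sigma$ has area $a<a_0$ and is therefore not minimal. So there is a vector field $Y$ with $\delta_Y|\Sigma|=1$.

Given $X$, let $\phi_s$ be the composition of the flows of $X$ and $Y$ for times $s_1$ and $s_2$. By lemma~\ref{lem:danskin}, \eqref{eq:Acont} and the intermediate value theorem, for each small $s_1$ there is $s_2=-s_1\delta_X|\Sigma|+o(s_1)$ with $\phi_s(\Omega)\in\CC(a)$. Minimality gives
\[
0\le s_1\big(\delta_X\CW_\eps(\Sigma)-\delta_X|\Sigma|\;\delta_Y\CW_\eps(\Sigma)\big)+o(s_1)
\]
for both signs of $s_1$. Thus \eqref{eq:weak} holds with $\lambda=\delta_Y\CW_\eps(\Sigma)$.

\subsection{Regularity}

\begin{proposition}\label{prop:reg}
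Let $\eps\in[0,1]$ and let $\Omega$ be a strictly outward minimizing minimizer of $\CW_\eps$ in $\CC(a)$. Then $\Sigma=\del\Omega$ is smooth and connected, satisfies \eqref{eq:strong}, and has $H>0$.
\end{proposition}

\begin{proof}
Write $\Sigma$ locally as the graph of $u\in W^{2,4}$ over a disc. Then $H=-\sigma^{ij}\del_{ij}u+c$, where $\sigma^{ij}$ and $c$ are smooth functions of $(x,u,Du)$ and $\sigma$ is positive definite. Let $d=3$ if $\eps>0$ and $d=1$ if $\eps=0$. For a cut-off function $\zeta$ put $z=\zeta Jw$. Testing \eqref{eq:weak} with the variation $u+t\zeta\varphi$ gives
\begin{equation}\label{eq:double}
\int z\,\sigma^{ij}\del_{ij}\varphi\,dx=\int Q^i\del_i\varphi+Q^0\varphi\,dx.
\end{equation}
Here the $Q^i,Q^0$ are polynomials of degree at most $d+1$ in $D^2u$, with coefficients that are smooth in $(x,u,Du)$. By density, \eqref{eq:double} holds for all $\varphi\in W^{2,4}$.

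Suppose that $Q\in L^s$, and let $1<p<\infty$ satisfy $\frac1p>\frac1s-\frac12$. For smooth $h$ solve $\sigma^{ij}\del_{ij}\varphi=h$ with zero boundary values. The coefficients are continuous, so $\varphi\in W^{2,4}$, and with the dual exponents $s',p'$,
\[
\|\varphi\|_{W^{1,s'}}\le C\|\varphi\|_{W^{2,p'}}\le C\|h\|_{L^{p'}}.
\]
Inserting $\varphi$ in \eqref{eq:double} shows that $z\in L^p$. So locally $H\in L^{dp}$, hence $D^2u\in L^{dp}$ and $Q\in L^{dp/(d+1)}$.

If $d=3$ we start with $s=1$. One step gives every $s<3/2$, and a second step gives $s=2$. If $d=1$ we have $s=2$ from the outset. In both cases one more step shows that locally $u\in W^{2,p}$ for all $p<\infty$.

We can now rewrite \eqref{eq:double} as
\[
\int z\,\del_i(\sigma^{ij}\del_j\varphi)\,dx=\int\hat Q^i\del_i\varphi+Q^0\varphi\,dx,
\]
where $\hat Q^i=Q^i+z\,\del_j\sigma^{ij}$ has the same structure as $Q^i$. The divergence form equation $\del_i(\sigma^{ij}\del_j\tilde z)=Q^0-\del_i\hat Q^i$ has a solution $\tilde z$ that lies in $W_0^{1,p}$ for all $p<\infty$. Testing with solutions of the Dirichlet problem for the same operator shows that $z=\tilde z$. Hence $w\in C^{0,\alpha}$. As $f_\eps'$ has a smooth inverse, $H\in C^{0,\alpha}$ and $u\in C^{2,\alpha}$. If $u\in C^{l+2,\alpha}$, the Schauder estimates give $z\in C^{l+1,\alpha}$ and then $u\in C^{l+3,\alpha}$. So $\Sigma$ is smooth and satisfies \eqref{eq:strong}.

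We have $w\ge0$, and no component of $\Sigma$ is minimal. The strong maximum principle gives $w>0$, that is $H>0$.

If $\Sigma$ were disconnected, one of its components would be non-zero in $H_2(\overline\Omega;\mathbf Z_2)$, since $\Omega$ is connected. Minimizing area in this class, with $\Sigma$ as a barrier, would give a closed embedded minimal surface of area less than $a_0$. Hence $\Sigma$ is connected.
\end{proof}

\subsection{The conclusion}

Let $\Omega_\eps$ be the minimizers from lemma~\ref{lem:exist}. Comparison with a fixed element of $\CC(a)$ bounds their energies for $\eps\le1$. By proposition~\ref{prop:reg} and theorem~\ref{thm:estimate}, their curvatures are uniformly bounded. Proposition~\ref{prop:compact} gives a limit $\Omega\in\CC(a)$ along a sequence $\eps\to0$. For every $\Omega'\in\CC(a)$,
\[
\CW(\del\Omega)\le\liminf\CW_\eps(\del\Omega_\eps)\le\lim\CW_\eps(\del\Omega')=\CW(\del\Omega').
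\]
Let $\Omega_a$ be a maximal hull of $\Omega$. It is a strictly outward minimizing minimizer of $\CW$ in $\CC(a)$. Proposition~\ref{prop:reg} with $\eps=0$ shows that $\Sigma_a=\del\Omega_a$ is smooth and connected, and has the first two properties in theorem~\ref{thm:main}.

For the third property, let $\Omega_j$ be domains of perimeter $a$ that converge to $\Omega_a$ in $C^2$. It suffices to show that $\CA(\Omega_j)=a$ for large $j$, since then $\Omega_j\in\CC(a)$. We have $\Omega_j\in\CS$ by lemma~\ref{lem:join}. Hulls $E_j$ of $\Omega_j$ thus have perimeter at most $a$, and bounded mean curvature by lemma~\ref{lem:hull}. By proposition~\ref{prop:compact} every subsequence has a further subsequence converging in $C^1$. The limit is a hull of $\Omega_a$, and so equals $\Omega_a$. Since $H>0$ on $\Sigma_a$, the inequality \eqref{eq:calib} applies to $\Omega_j$ with $\tau$ independent of $j$. This gives $P(E_j)\ge a$ for large $j$.

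Finally, by Meeks, Simon and Yau \cite[Theorem $1'$ and Proposition 1]{MSY}, a compact connected orientable three-manifold with strictly mean convex boundary $\Sigma$ is either a handlebody or contains a closed embedded minimal surface of area at most $|\Sigma|$. The second case is excluded for $\overline\Omega_a$. This completes the proof of theorem~\ref{thm:main}.\qed

\section{The minimal energy as a function of the area}\label{sec:profile}

For fixed $G$ let
\[
\beta(a)=\min_{\Omega\in\CC(a)}\CW(\del\Omega)=\CW(\Sigma_a),
\]
and let $\lambda_a$ be the Lagrange parameter of $\Sigma_a$. We derive differential inequalities for $\beta$, much as Bray \cite{Bray} does for the isoperimetric profile. The computation behind them is that of Geroch's monotonicity formula, cf.\ \cite{HI,LMS11}.

\begin{lemma}\label{lem:beta}
The function $\beta$ is continuous on $(0,a_0)$, and
\[
\beta(a+h)\le\beta(a)+\lambda_ah+o(h)\qquad\text{as }h\to0.
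\]
\end{lemma}

\begin{proof}
Move $\Omega_a$ by the flow of a field $Y$ with $\delta_Y|\Sigma_a|=1$. At time $t$ the energy is $\beta(a)+\lambda_at+o(t)$. The value of $\CA$ is continuous in $t$ and equals $a+t+o(t)$ by lemma~\ref{lem:danskin}. This proves the inequality, and with it upper semicontinuity.

If $a_j\to a$, the energies $\beta(a_j)$ are therefore bounded. By theorem~\ref{thm:estimate} and proposition~\ref{prop:compact}, the $\Omega_{a_j}$ subconverge to an element of $\CC(a)$. Thus $\beta(a)\le\liminf\beta(a_j)$.
\end{proof}

Below we use that a continuous function is non-increasing if its upper right derivative is non-positive at every point.

\subsection{Proof of Theorem \ref{thm:global}}

Let $G$ be a point. If $\Ric\ge0$, then $\lambda_a\le0$ by \eqref{eq:lambda}, so $\beta$ is non-increasing. If $\Ric>0$, then $\lambda_a\le-\min\Ric<0$, so $\beta$ is strictly decreasing.

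Let $\iota:\Sigma\to M$ be a closed immersed surface of area $a$, with image $Z$. It is null-homologous mod $2$, because every non-zero class in $H_2(M;\mathbf Z_2)$ contains a smooth embedded area minimizer, whose area is at least $a_0$. Choose self-transverse immersions $\iota_j\to\iota$ in $C^\infty$. The image of $\iota_j$ is the boundary of an open set $D_j$ with $P(D_j)=a+o(1)$. By lemma~\ref{lem:S} we may assume that $D_j\in\CS$.

Let $x\in\del N_\delta(D_j)$ and let $y$ be a nearest point of $\del D_j$. Every sheet through $y$ is tangent to $\del B_\delta(x)$, so by transversality there is only one. Hence $x=\exp_y(\delta\nu)$, where $\nu$ is the outer normal of $D_j$. Thus $\del N_\delta(D_j)$ is contained in the outer parallel surface of the simple points of $\iota_j$. For small $\delta$ this parallel surface is smooth and immersed. Its curvature is bounded uniformly in $j$, and its area and energy exceed those of $\iota_j$ by at most $C\delta$. In particular $N_\delta(D_j)\in\CS$.

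Choose $\delta_j\to0$ and let $E_j$ be a hull of $N_{\delta_j}(D_j)$. Its boundary is minimal off the parallel surface. At almost every point where the two surfaces meet, they have the same $|H|$. Therefore
\[
P(E_j)\le a+o(1),\qquad\CW(\del E_j)\le\CW(\Sigma)+o(1),\qquad0\le H\le C.
\]
By proposition~\ref{prop:compact} the $E_j$ subconverge to an outward minimizing domain $E$ with $P(E)\le a$, $\CW(\del E)\le\CW(\Sigma)$, and $H=0$ on $\del E\setminus Z$. Let $\Omega$ be a maximal hull of one component of $E$, and put $a'=P(\Omega)$. Then $0<a'\le a$ and $\Omega\in\CC(a')$. By lemma~\ref{lem:hull},
\[
\CW(\Sigma)\ge\CW(\del\Omega)\ge\beta(a')\ge\beta(a).
\]

Suppose that equality holds and $\Ric>0$. Then $a'=a$ and $\Omega$ is a minimizer in $\CC(a)$. By proposition~\ref{prop:reg}, $\del\Omega$ is smooth and connected with $H>0$. On the other hand, lemma~\ref{lem:hull} shows that $H=0$ on $\del\Omega\setminus Z$. Thus $\del\Omega\subset Z$. Since $|\del\Omega|=a=|\Sigma|$, the open set $\iota^{-1}(M\setminus\del\Omega)$ has zero area and is empty. So $\iota$ is a covering of $\del\Omega$ of degree one.\qed

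\subsection{Proof of Theorem \ref{thm:hawking}}

Let again $G$ be a point. Eliminating the Ricci term from \eqref{eq:lambda} and \eqref{eq:gauss} gives
\[
a\lambda_a=2\pi\chi(\Sigma_a)-\tfrac12\beta(a)
-\int_{\Sigma_a}|\nabla\log H|^2+\tfrac12|\Acirc|^2+\tfrac12\Sc\dmu
\le4\pi-\tfrac12\beta(a)-3ka,
\]
because $\Sigma_a$ is connected. Up to a positive constant factor, $m_k(\Sigma_a)$ equals
\[
m(a)=a^{1/2}(8\pi-\beta(a)-2ka).
\]
By lemma~\ref{lem:beta}, the lower right derivative of $m$ is at least
\[
a^{-1/2}\big(4\pi-\tfrac12\beta(a)-3ka-a\lambda_a\big)\ge0.
\]
So $m$ is non-decreasing. Small geodesic balls $B_r$ have bounded energy, and $a_r=\CA(B_r)\to0$ as $r\to0$. Hence $m(a_r)\ge-Ca_r^{1/2}$, and it follows that $m\ge0$.

Assume that $m(a)=0$ for some $a$. Then $m=0$ on $(0,a]$. Consequently $m_k(\del\Omega)\le0$ for every connected outward minimizing domain $\Omega$ with $P(\Omega)\le a$. We test this with the spheres of Mondino and Templeton-Browne \cite[Section 1.3]{MTB}. For $y\in M$ and small $\rho$, they construct spheres $S_\rho$ given in normal coordinates at $y$ by $\Theta\mapsto\rho(1-\omega(\Theta))\Theta$, where
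\[
\omega=\rho^2\big(\tfrac1{18}\Sc-\tfrac16\Ric(\Theta,\Theta)\big)+O(\rho^3)\qquad\text{in }C^{4,\alpha}(S^2),
\]
such that
\[
m_0(S_\rho)=\tfrac1{12}\Sc\rho^3
+\big(\tfrac1{120}\Delta\Sc+\tfrac1{90}|\Ric-\tfrac13\Sc g|^2-\tfrac1{144}\Sc^2\big)\rho^5+O(\rho^6).
\]
All curvature terms are evaluated at $y$. The leading term of $\omega$ has mean zero, so $|S_\rho|=4\pi\rho^2(1-\frac1{18}\Sc\rho^2+O(\rho^3))$. This yields
\begin{equation}\label{eq:expand}
\begin{split}
m_k(S_\rho)&=\tfrac1{12}(\Sc-6k)\rho^3\\
&\quad+\big(\tfrac1{120}\Delta\Sc+\tfrac1{90}|\Ric-\tfrac13\Sc g|^2-\tfrac1{144}\Sc(\Sc-6k)\big)\rho^5+O(\rho^6).
\end{split}
\end{equation}

We check that the ball $B$ bounded by $S_\rho$ is outward minimizing. It belongs to $\CS$, so a hull $E$ of $B$ has perimeter at most $C\rho^2$. The surface $\del E$ is minimal outside $B_{2\rho}(y)$. By the monotonicity formula, $\del E\subset B_{L\rho}(y)$ with $L$ independent of $\rho$. The set $E$ cannot contain the complement of this ball, since lemma~\ref{lem:join} would then give $M\in\CS$. So $E\subset B_{L\rho}(y)$. For small $\rho$, the outer parallel surfaces of $S_\rho$ up to distance $2L\rho$ are smooth and mean convex. Thus $P(E)\ge P(B)$ by \eqref{eq:calib}.

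It follows that $m_k(S_\rho)\le0$ for all $y$ and all small $\rho$. By \eqref{eq:expand} we get first $\Sc\equiv6k$ and then $\Ric\equiv2kg$. In dimension three this means constant sectional curvature $k$.\qed

\subsection{Proof of Theorem \ref{thm:systole}}

Let $G$ be a shortest non-contractible loop. It is a simple closed geodesic of length $\ell=\sys(M)$. The handlebody $\Omega_a$ contains a non-contractible loop, so $\chi(\Sigma_a)\le0$. Adding \eqref{eq:lambda} and \eqref{eq:gauss} gives
\[
\beta(a)+a\lambda_a=4\pi\chi(\Sigma_a)-\int_{\Sigma_a}|\nabla\log H|^2+\Sc-\Ric(\nu,\nu)\dmu\le-4a.
\]
By lemma~\ref{lem:beta}, the function $a\beta(a)+2a^2$ is non-increasing.

The boundary of the tube $N_\rho(G)$ has area $2\pi\ell\rho(1+o(1))$ and energy $\pi\ell\rho^{-1}(1+o(1))$ as $\rho\to0$. For small $\rho$ the tube belongs to $\CS$. Hence $a_\rho=\CA(N_\rho(G))$ is at most this area, and
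\[
a_\rho\to0,\qquad a_\rho\beta(a_\rho)\le2\pi^2\ell^2+o(1).
\]
We conclude that
\[
a\beta(a)+2a^2\le2\pi^2\ell^2\qquad\text{for all }a\in(0,a_0).
\]
Since $\beta\ge0$, letting $a\to a_0$ gives $a_0\le\pi\ell$.

A round lens space $S^3/\mathbf Z_n$ has systole $2\pi/n$. The preimage in $S^3$ of a closed embedded minimal surface is connected, by Frankel's theorem. If $n\ge3$ it is not a sphere, because $\mathbf Z_n$ acts freely on it. Its area is then at least $2\pi^2$ by \cite{MN14}. So $a_0\ge2\pi^2/n=\pi\sys(M)$, and equality holds.\qed

\end{document}
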